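\documentclass[12pt]{article}

\usepackage{mathtools,amssymb,amsthm,fullpage}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\let\leq\leqslant
\let\geq\geqslant

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
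\newtheorem{example}[theorem]{Example}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Random Metamaterial Networks\\ and the\\ Absence of Inner Point Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The inner spectrum of a conductivity $a$ consists of those $\lambda$ for which the divergence form problem with the sign-changing coefficient $a-\lambda$ is ill-posed. For networks on $\Z^d$, $d\geq2$, with independent, identically distributed conductances, we prove that the inner spectrum almost surely contains no eigenvalue. In physical terms, such a lossless random network has no localised plasmon mode at any frequency. The law of the conductances may be any compactly supported, absolutely continuous law. We also obtain a logarithmic bound on the concentration of all spectral measures. The same conclusions hold for bounded self-adjoint convolution operators whose symbol has a jump or a directional discontinuity, perturbed by a random potential of arbitrary strength. They also hold for dipolar hopping of order $|x|^{-d}$, where delocalisation was predicted by Levitov. The main new tool is a Bessel type inequality for Green's functions. It allows us to carry long-range interactions from complex values of $\lambda$ to the real axis, losing only an arbitrarily small power of a logarithm.
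\end{abstract}

\tableofcontents

\section{Introduction}\label{s:int}

This article asks whether disorder can trap the resonances of a metamaterial. Mathematically, this is a question about the spectral type of a conductivity compressed to the space of gradient fields.

Let $\iota_0$ be the embedding of the gradient fields into all square integrable vector fields. The problem $-\dive(a-\lambda)\grad u=f$ is well-posed precisely when $\iota_0^*a\iota_0-\lambda$ is invertible, see \cite{TW14}. Waurick \cite{W22} calls $\sigma(\iota_0^*a\iota_0)$ the \textbf{inner spectrum} of $a$, and its eigenvalues the \textbf{inner point spectrum}. He analyses these sets for piecewise constant laminates and follows the inner spectrum through periodic homogenisation. The same operator underlies the spectral representation of effective conductivities \cite{GP83}. For two phases it is essentially the Neumann--Poincar\'e operator, whose spectrum for periodic arrays is studied in \cite{BDT19}. Its eigenvectors are the plasmon modes of the medium.

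We consider random media, in the network form commonly used for them in physics, see, e.g., \cite{JL98}. Every edge $e$ of $\Z^d$ carries a random number $a_e$. If $a_e>0$, one may think of an inductance $1/a_e$ in parallel with a unit capacitance, and of $\lambda$ as the squared frequency.

Two simple cases show what is at stake. For $d=1$, gradient fields are dense in $\ell_2$. Hence $\iota_0^*a\iota_0=a$, and there is a basis of eigenvectors, each supported on one edge. For $d\geq2$, let $a$ equal $\alpha\neq0$ on one edge and $0$ elsewhere. Then $\alpha/d$ is an eigenvalue, and the eigenvector is a dipole field of size $|x|^{-d}$. Two such defects at distance $r$ share their modes if their values differ by less than about $r^{-d}$. For random values this has probability of order $r^{-d}$, and $\sum_{x\neq 0}|x|^{-d}$ diverges, although only logarithmically.

This count of resonances goes back to Anderson \cite{A58}. Levitov \cite{L89,L90} developed it into a non-rigorous renormalisation argument, which predicts that dipolar interaction prevents localisation however strong the disorder is; see also \cite{AAE11}. For plasmons in random composites, Anderson localisation was proposed in \cite{SSS99}. It was then argued in \cite{SFB01} that not all modes can be strongly localised, and the computations in \cite{JL98} indicate multifractal fields.

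On the rigorous side, Aizenman and Molchanov \cite{AM93} proved pure point spectrum at strong disorder for hopping of order $|x|^{-d-\varepsilon}$; see \cite{JS26a,JS26b} for recent localisation results with power-law hopping. Ammari and Qiu \cite{AQ26} exclude absolutely continuous spectrum for a long-range model of a chain of resonators, leaving open whether its spectrum is pure point. Aizenman and Warzel \cite{AW13} used resonances to prove delocalisation on trees, where the volume grows exponentially. For the nearest-neighbour Anderson model, the preprints \cite{O26a,O26b} obtain an interval of absolutely continuous spectrum at weak disorder for $d\geq3$, and pure point spectrum at every disorder for $d=2$. We know of no published proof of the absence of eigenvalues for random networks or for Levitov's model.

We show that for $d\geq2$, and for independent conductances with any common compactly supported density,
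\[
  \iota_0^*a\iota_0\quad\text{almost surely has no eigenvalues.}
\]
No decay of a hypothetical eigenvector is assumed beyond square summability, and there is no small parameter. The proof is quantitative and covers Levitov's model as well.

The obstacle to a rigorous count of resonances is screening. The interaction of two sites is given by the Green's function of the random medium, which might be much smaller than $r^{-d}$. We argue by contradiction as follows. If there are eigenvalues, then many sites are \emph{tame}: their Green's functions stay under control in $\ell_2$, and they can be tuned into resonance. The count of resonances shows that, close to the real axis, the average interaction of tame sites at some large distance $r$ is at most of order $r^{-d}/\log r$. Away from the real axis, this interaction is of order $r^{-d}$. The latter follows from a normal family argument of the kind used for holomorphic $G$-convergence in \cite{W22}.

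To compare the two regimes we use Cauchy's formula on Privalov's sawtooth domains, see \cite{K98}, with one domain and one outer function for each site. The trivial resolvent bound would cost a small power of $r$ here, and we only have a logarithm to spare. The decisive step is therefore a Bessel type inequality for tame sites, Theorem \ref{thm:bessel}, which reduces the cost to a small power of $\log r$. We prove it by tuning many sites into resonance at once and counting the possible outcomes.

The article is organised as follows. Section \ref{sec:mr} states the main results, and Section \ref{sec:abs} reduces them to one abstract theorem. Tame sites are introduced in Section \ref{sec:tame}. Section \ref{sec:one} contains the count of resonances and Section \ref{sec:many} the Bessel type inequality. In Section \ref{sec:limit} we combine the two and prove the abstract theorem. The more technical proofs are collected in Section \ref{sec:proofs}, and Section \ref{sec:con} lists what remains open.

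All Hilbert spaces are complex, with scalar products linear in the second argument. We write $|E|$ for the Lebesgue measure of $E\subseteq\R$ and $\#S$ for the cardinality of $S$. For $z$ in the upper half-plane $\C_+$ we always put $\eta\coloneqq\Im z$.

\section{The main theorems}\label{sec:mr}

Throughout, $\varrho$ is an absolutely continuous probability measure on $\R$ with compact support. We call a finite Borel measure $\mu$ on $\R$ \textbf{log-diffuse} if, for all $\gamma\in(0,1)$,
\begin{equation}\label{eq:ld}
 \liminf_{\eta\downarrow0}\ |\log\eta|^{\gamma}\,\mu([\lambda-\eta,\lambda+\eta])=0\quad\text{for $\mu$-a.e.\ }\lambda\in\R.
\end{equation}
A log-diffuse measure has no atoms.

Identify the edges of $\Z^d$ with $\X=\Z^d\times\{1,\ldots,d\}$. Define
\[
 \grad\colon\ell_2(\Z^d)\to\ell_2(\X),\quad(\grad u)(x,j)\coloneqq u(x+e_j)-u(x),
\]
and $\dive\coloneqq-\grad^*$. Let $g_0(\Z^d)\coloneqq\overline{\ran}(\grad)$, with canonical embedding $\iota_0\colon g_0(\Z^d)\hookrightarrow\ell_2(\X)$. Bounded functions are identified with multiplication operators.

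\begin{theorem}\label{thm:net}
Let $d\geq2$, and let $a=(a_e)_{e\in\X}$ be independent random variables with law $\varrho$. Then the following statements hold almost surely.
\begin{enumerate}
\item[(a)] $\spt\varrho\subseteq\sigma(\iota_0^*a\iota_0)\subseteq\conv\spt\varrho$.
\item[(b)] The inner point spectrum is empty: for every $\lambda\in\R$, the only $q\in g_0(\Z^d)$ with $\dive((a-\lambda)q)=0$ is $q=0$.
\item[(c)] The spectral measure of every vector in $g_0(\Z^d)$ with respect to $\iota_0^*a\iota_0$ is log-diffuse.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (a) is elementary. In the terminology of \cite{W22}, part (b) says that the whole inner spectrum is inner continuous spectrum. It fails for $d=1$. It also fails whenever $\varrho$ has an atom, since $\grad\delta_x$ is an eigenvector if all edges at $x$ carry the same value. A two-phase network is covered as soon as its two values are subject to an arbitrarily small absolutely continuous tolerance.
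\end{remark}

As a consequence, the sign-changing problem fails to be solvable even for a single dipole source. Let $\mu_e$ be the spectral measure of $\iota_0^*\delta_e$. The \textbf{density of states} $\E\mu_e$ does not depend on $e$, by symmetry.

\begin{corollary}\label{cor:ill}
In the situation of Theorem \ref{thm:net}, the following holds for almost every $\lambda$ with respect to the density of states. Almost surely there is an edge $e$ such that $\dive((a-\lambda)q)=\dive\delta_e$ has no solution $q\in g_0(\Z^d)$.
\end{corollary}

The mechanism is not restricted to networks. The \textbf{symbol} of a bounded convolution operator on $\ell_2(\Z^d)$ is the bounded $2\pi\Z^d$-periodic function by which it multiplies $\hat f(\theta)=\sum_xf(x)\e^{-\ii x\cdot\theta}$.

\begin{theorem}\label{thm:and}
Let $d\geq1$, and let $J$ be a bounded self-adjoint convolution operator on $\ell_2(\Z^d)$ with kernel $j$ and symbol $h$. Assume one of the following conditions.
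\begin{enumerate}
\item[(i)] For some $\theta_0\in\R^d$, the limit $h_0(\xi)=\lim_{r\to\infty}h(\theta_0+\xi/r)$ exists for a.e.\ $\xi\in\R^d$, and $h_0$ is not a.e.\ constant.
\item[(ii)] $j(x)=|x|^{-d}\big(j_0(x/|x|)+o(1)\big)$ as $|x|\to\infty$, where $j_0$ is continuous and not identically zero.
\end{enumerate}
Let $(a_x)_{x\in\Z^d}$ be independent with law $\varrho$. Then, almost surely, all spectral measures of $J+a$ are log-diffuse. In particular, $J+a$ has no eigenvalues.
\end{theorem}

\begin{example}
For $d\geq2$, condition (ii) holds for the dipolar kernel $j(x)=(|x|^2-dx_1^2)/|x|^{d+2}$, $j(0)=0$, which defines a bounded operator by \cite{CZ54}. Condition (i) holds for every bounded real symbol that jumps across a smooth hypersurface. In both cases $J$ may be multiplied by an arbitrarily small non-zero real number. Thus the exponent $d+\varepsilon$ in the localisation theorem of \cite{AM93} cannot be replaced by $d$, at any energy and at any strength of the disorder.
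\end{example}

\section{Abstract random operators}\label{sec:abs}

Both models fit into the following framework.

\begin{setting}\label{set}
Let $d,\nu\geq1$, $\X\coloneqq\Z^d\times\{1,\ldots,\nu\}$ and $H\coloneqq\ell_2(\X)$. Let $P$ be a non-random orthogonal projection and $J$ a non-random bounded self-adjoint operator on $H$, both commuting with translations. Let $\iota\colon\ran(P)\hookrightarrow H$ be the embedding. For $a\in(\spt\varrho)^\X$, distributed according to $\PP\coloneqq\varrho^{\otimes\X}$, put
\[
 T\coloneqq\iota^*(J+a)\iota,\qquad R(z)\coloneqq\iota(T-z)^{-1}\iota^*.
\]
Fix $M\geq1$ with $\spt\varrho\subseteq[-M,M]$ and $\|T\|\leq M$ for all $a$. We identify $x\in\Z^d$ with $(x,1)\in\X$ and call it a \textbf{site}. We write $R_{xy}\coloneqq\langle\delta_x,R\delta_y\rangle$, and we let $\mu$ be the spectral measure of $\iota^*\delta_0$ with respect to $T$.
\end{setting}

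We call a bounded operator $A$ on $H$ \textbf{long-ranged} if there is $c_0\in(0,1)$ such that, for all large $r\in\{2^l;l\in\N\}$, there are $\varphi_r,\psi_r\colon\Z^d\to\C$ with
\begin{equation}\label{eq:lr}
 |\varphi_r|,|\psi_r|\leq\1_{\{|x|\leq r/c_0\}},\quad\dist(\spt\varphi_r,\spt\psi_r)\geq c_0r,\quad|\langle\varphi_r,A\psi_r\rangle|\geq c_0r^d.
\end{equation}

\begin{theorem}\label{thm:abs}
Assume Setting \ref{set}. Suppose that $P$ is long-ranged, or that $P=1$ and $J$ is long-ranged. Then $\mu$ is almost surely log-diffuse.
\end{theorem}

The hypothesis is checked with the next lemma, which is proved in Section \ref{sec:proofs}.

\begin{lemma}\label{lem:lr}
A bounded convolution operator on $\ell_2(\Z^d)$ satisfying (i) or (ii) of Theorem \ref{thm:and} is long-ranged.
\end{lemma}

\begin{proof}[Proof of Theorems \ref{thm:net} and \ref{thm:and}]
For Theorem \ref{thm:and}, take $\nu=1$ and $P=1$. For Theorem \ref{thm:net}, take $\nu=d$, $J=0$ and $P=\iota_0\iota_0^*$. After Fourier transformation, this $P$ projects onto the vector $(\e^{\ii\theta_j}-1)_j$. Its compression to $\ell_2(\Z^d)$ therefore has the symbol
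\[
 h(\theta)=\frac{\sin^2(\theta_1/2)}{\sum_{j=1}^d\sin^2(\theta_j/2)},\qquad h(\xi/r)\to\frac{\xi_1^2}{|\xi|^2}.
\]
The limit is not constant, as $d\geq2$. So Theorem \ref{thm:abs} applies in both cases. By translations and permutations of the coordinates, almost surely the spectral measure $\mu_e$ of $\iota^*\delta_e$ is log-diffuse for every $e\in\X$.

Fix such an $a$, a vector $f$ with spectral measure $\mu_f$, and $\gamma\in(0,1)$. Let $F$ be the Borel set on which the lower limit in \eqref{eq:ld}, formed with $\mu_f$, is positive. By the differentiation theorem for measures, $\mu_f([\lambda-\eta,\lambda+\eta])/\mu_e([\lambda-\eta,\lambda+\eta])$ has a finite limit for $\mu_e$-a.e.\ $\lambda$. Hence $\mu_e(F)=0$ for all $e$. The vectors $\iota^*\delta_e$ are total, so $\1_F(T)=0$ and $\mu_f(F)=0$. Thus all spectral measures are log-diffuse, and there is no eigenvalue.

In Theorem \ref{thm:net}(a), the second inclusion follows from the numerical range. For the first, note that almost surely, for all $\lambda\in\spt\varrho$ and $\varepsilon>0$, there is a vertex $x$ with $|a_e-\lambda|<\varepsilon$ on all edges at $x$. Then $\|(T-\lambda)\grad\delta_x\|\leq\varepsilon\|\grad\delta_x\|$.
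\end{proof}

From now on we assume the hypotheses of Theorem \ref{thm:abs}. We record some standard identities. For $z,\zeta\in\C_+$ and $f\in H$ we have $\|R(z)\|\leq1/\eta$, $R'(z)=R(z)^2$, and
\begin{gather}
 \eta\|R(z)f\|^2=\eta\|R(z)^*f\|^2=\Im\langle f,R(z)f\rangle,\label{eq:ward}\\
 \|R(z)f\|\leq(1+|z-\zeta|/\eta)\,\|R(\zeta)f\|.\label{eq:harnack}
\end{gather}
If $\tilde R$ belongs to another bounded real configuration $\tilde a$, and $b\coloneqq\tilde a-a$, then
\begin{equation}\label{eq:res}
 R-\tilde R=\tilde RbR=Rb\tilde R.
\end{equation}
The hypotheses imply $P\delta_x\neq0$ for all sites $x$, so $\Im R_{xx}(z)>0$. We may thus define $t_x(z)\in\C_+$ by
\[
 R_{xx}(z)=\frac1{a_x-t_x(z)}.
\]
If $\tilde a$ differs from $a$ only at the site $y$, then \eqref{eq:res} gives
\begin{equation}\label{eq:rank1}
 \tilde R_{yx}=\frac{R_{yx}}{1+b_yR_{yy}}=\frac{a_y-t_y}{\tilde a_y-t_y}R_{yx},\qquad\tilde R\delta_x=R\delta_x-b_y\tilde R_{yx}R\delta_y.
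\end{equation}
Taking $x=y$ shows that $t_y$ does not depend on $a_y$.

\section{Tame sites -- spectral averaging}\label{sec:tame}

The site $x$ is in resonance at $z$ if $a_x$ is close to $t_x(z)$. We single out the sites that are not in resonance, but have a fair chance to be after $a_x$ is drawn again. For an integer $n\geq1$, let
\[
 Q_n\coloneqq\{\tau\in\R;\ \varrho([\tau-\delta,\tau+\delta])\geq\delta/n\text{ for all }\delta\in(0,1]\}.
\]
These are increasing compact subsets of $\spt\varrho$. By Lebesgue's differentiation theorem, $\varrho(\bigcup_nQ_n)=1$.

Let $K\geq1$. A site $x$ is \textbf{$K$-tame at $z\in\C_+$} if there is $\tau_x\in Q_n$ with
\[
 |a_x-\tau_x|\geq1/n\quad\text{and}\quad|t_x(z)-\tau_x|\leq K\eta.
\]
The parameter $n$ is suppressed in this terminology. If $x$ is $K$-tame at $z$ and $\eta\leq1/(2nK)$, then \eqref{eq:ward} yields
\begin{equation}\label{eq:tame}
 \frac1{2n}\leq|a_x-t_x|\leq3M,\qquad\|R\delta_x\|^2=\frac{\Im t_x}{\eta|a_x-t_x|^2}\leq4n^2K.
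\end{equation}

For $\lambda\in\R$, consider the cone $C_\lambda\coloneqq\{z;\ |\Re z-\lambda|\leq2\eta,\ 0<\eta\leq1\}$. Let $\gamma\in(0,1)$, and let $I$ be a closed interval of length $1$. We define $E_x=E_x^{\gamma,n,I}$ to be the set of all $\lambda\in I$ for which there is $\tau\in Q_n$ with
\begin{equation}\label{eq:E}
 |a_x-\tau|\geq1/n\quad\text{and}\quad|t_x(z)-\tau|\leq n\eta\log^\gamma(\e/\eta)\quad(z\in C_\lambda).
\end{equation}
By \eqref{eq:res}, $t_x(z)$ is jointly continuous in $z$ and $a$, with the product topology for $a$. Hence $\{(a,\lambda);\lambda\in E_x\}$ is compact. The following reduction adapts the argument of Simon and Wolff \cite{SW86}.

\begin{proposition}\label{prop:red}
Suppose that $|E_0^{\gamma,n,I}|=0$ almost surely, for all $\gamma$, $n$ and $I$. Then $\mu$ is almost surely log-diffuse.
\end{proposition}

\begin{proof}
Fix all variables except $a_0$, and write $\mu^{(s)}$ for the measure $\mu$ with $a_0=s\in\R$. Since $\int_\R\Im(s-t_0(z))^{-1}\dd s=\pi$, the measure $\int_\R\mu^{(s)}\dd s$ has the same Poisson integral as Lebesgue measure. So the two are equal. As $\varrho$ is absolutely continuous, every jointly measurable random set $F\subseteq\R$ not depending on $a_0$ satisfies
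\begin{equation}\label{eq:av}
 |F|=0\text{ a.s.}\quad\Longrightarrow\quad\mu(F)=0\text{ a.s.}
\end{equation}

Define $F^{\gamma,n,I}$ like $E_0^{\gamma,n,I}$, but without the first condition in \eqref{eq:E}. This set does not depend on $a_0$. For $\lambda\in F^{\gamma,n,I}$, neither does $\tau=\lim_{\eta\downarrow0}t_0(\lambda+\ii\eta)$. Unless $a_0=\tau$, we have $\lambda\in\bigcup_{n'}E_0^{\gamma,n',I}$. By Fubini's theorem and the assumption, $|F^{\gamma,n,I}|=0$ almost surely. Hence, almost surely, $a_0\in\bigcup_nQ_n$ and $\mu(F^{\gamma,n,I})=0$ for all rational $\gamma$, all $n$, and all $I$ with integer endpoints.

It suffices to check \eqref{eq:ld} for rational $\gamma$. Suppose that the lower limit is positive at $\lambda$. Then there is $c>0$ such that, for all $z\in C_\lambda$,
\[
 \frac1{|a_0-t_0(z)|}\geq\Im R_{00}(z)\geq\frac{\mu([\lambda-\eta,\lambda+\eta])}{10\eta}\geq\frac{c}{\eta\log^\gamma(\e/\eta)}.
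\]
So $\lambda$ lies in one of the countably many $\mu$-null sets $F^{\gamma,n,I}$, with $\tau=a_0$.
\end{proof}

\section{Tame sites -- a single resonance}\label{sec:one}

The next estimate is our form of the count of resonances in \cite{A58,L89}. In this section and the next, $c$ and $C$ denote positive constants depending only on $n$ and $M$.

\begin{proposition}\label{prop:pair}
Let $K\geq1$ and $z\in\C_+$ with $\eta\leq1/(2nK)$. Let $G$ be the set of sites that are $K$-tame at $z$. Then, for every site $x$,
\[
 \E\sum_{y\neq x}\1_{\{x,y\in G\}}\min\Big\{|R_{yx}(z)|,\frac{|R_{yx}(z)|^2}{K\eta}\Big\}\leq CK.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:tame}, the terms with $|R_{yx}|>1$ add up to at most $\1_{\{x\in G\}}\|R\delta_x\|^2\leq CK$. To treat the others, let $\tilde a$ arise from $a$ by drawing $a_y$ again. This preserves $\PP$, so
\begin{equation}\label{eq:one}
 1\geq\sum_{y\neq x}\E\frac{|R_{yx}|^2}{K+\|R\delta_x\|^2}=\sum_{y\neq x}\E\int\frac{|\tilde R_{yx}|^2}{K+\|\tilde R\delta_x\|^2}\dd\varrho(\tilde a_y).
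\end{equation}
Let $a$ be such that $x,y\in G$ and $s\coloneqq|R_{yx}|\leq1$. By \eqref{eq:rank1} and \eqref{eq:tame}, $\|\tilde R\delta_x\|^2\leq CK(1+|\tilde R_{yx}|^2)$. The integrand in \eqref{eq:one} is therefore at least $cK^{-1}\min\{1,|\tilde R_{yx}|^2\}$.

Put $\delta\coloneqq\max\{s,K\eta\}\leq1$. With probability at least $\delta/n$ we have $|\tilde a_y-\tau_y|\leq\delta$. In this case $|\tilde a_y-t_y|\leq2\delta$, and \eqref{eq:rank1} gives $|\tilde R_{yx}|\geq s/(4n\delta)$. So the integral in \eqref{eq:one} is at least
\[
 \frac cK\,\frac{s^2}{\delta}=\frac cK\min\Big\{s,\frac{s^2}{K\eta}\Big\}.\qedhere
\]
\end{proof}

\section{Tame sites -- many resonances}\label{sec:many}

Let $w$ be a source on $N$ sites with $|w|\leq1$. The trivial bound is $\|R(z)w\|^2\leq N/\eta^2$. On tame sites, after a few of them are discarded, we gain almost a full factor $\eta$. It is essential that the bound holds for all $w$ simultaneously, since our sources will depend on $a$ in an uncontrolled way.

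\begin{theorem}\label{thm:bessel}
There is $L_0=L_0(n,M)$ with the following property. Let $\Lambda\subseteq\Z^d$ have $N\geq1$ elements, let $L\geq\max\{L_0,\log N\}$, and let $z\in\C_+$ with $\eta\leq1$. Let $G$ be the set of sites in $\Lambda$ that are $L$-tame at $z$. Then there is a random set $Z\subseteq\Lambda$ such that
\[
 \E\#Z\leq\frac{CN}L\big(1+\E\Im R_{00}(z)\big)
\]
and
\begin{equation}\label{eq:bessel}
 \|R(z)w\|^2\leq L^{301}\frac N\eta\quad\text{for all $w\in H$ with }|w|\leq\1_{G\setminus Z}.
\end{equation}
\end{theorem}

The value of the exponent is irrelevant. The theorem rests on the next lemma, which is proved in Section \ref{sec:proofs}.

\begin{lemma}\label{lem:key}
In the situation of Theorem \ref{thm:bessel}, let $\eta\leq1/(2nL)$ and $\Theta\coloneqq\eta NL^{-300}$. With probability at least $1-C(1+\E\Im R_{00}(z))/L$,
\begin{equation}\label{eq:key}
 \#\{x\in G;\ |(R(z)f)(x)|\geq1\}\leq N/L\quad\text{for all $f\in H$ with }\|f\|^2\leq\Theta.
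\end{equation}
\end{lemma}

The step from the lemma to the theorem follows the proof of Nikishin's factorisation theorem \cite{N70}.

\begin{proof}[Proof of Theorem \ref{thm:bessel}]
If $\eta>1/(2nL)$, the trivial bound gives \eqref{eq:bessel} with $Z=\emptyset$. So let $\eta\leq1/(2nL)$. Among the subsets of $\Lambda$ of least cardinality for which \eqref{eq:bessel} holds, let $Z$ be the first in a fixed enumeration. By Lemma \ref{lem:key}, it suffices to show that \eqref{eq:key} implies $\#Z\leq4N/L$.

Call a non-empty set $S\subseteq G$ \emph{heavy} if there is $f\in H$ with $|Rf|\geq1$ on $S$ and $\|f\|^2\leq\Theta\,\#S/(4N)$. Choose a maximal family of disjoint heavy sets $S_i$, with vectors $f_i$, and let $Z'$ be its union. Let $f\coloneqq\sum_i\pm f_i$ with independent uniform signs. The mean of $\|f\|^2$ is at most $\Theta/4$, so $\|f\|^2\leq\Theta$ with probability at least $3/4$. For $x\in S_i$, flipping the $i$th sign changes $(Rf)(x)$ by at least $2$ in modulus. So $|(Rf)(x)|\geq1$ with probability at least $1/2$. Both events occur together with probability at least $1/4$. Summing over $x\in Z'$ and using \eqref{eq:key}, we get $\#Z'\leq4N/L$.

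Let $\|g\|=1$ and $s>0$. By maximality, $\{x\in G\setminus Z';|(Rg)(x)|\geq s\}$ is not heavy. Considering $f=g/s$, we see that this set has at most $4N/(\Theta s^2)$ elements. Hence, for $|w|\leq\1_{G\setminus Z'}$,
\[
 |\langle R^*w,g\rangle|\leq\sum_{x\in G\setminus Z'}|(Rg)(x)|\leq\int_0^\infty\min\Big\{N,\frac{4N}{\Theta s^2}\Big\}\dd s=\frac{4N}{\sqrt\Theta}.
\]
By \eqref{eq:ward}, $\|Rw\|^2=\|R^*w\|^2\leq16L^{300}N/\eta$. Thus $Z'$ satisfies \eqref{eq:bessel}, and $\#Z\leq\#Z'$.
\end{proof}

\section{The limit of vanishing loss}\label{sec:limit}

We first show that, away from the real axis, the long-range interaction is visible on every stationary set of sites of positive density. Let $\varphi_r,\psi_r$ be as in \eqref{eq:lr}, for $A=P$ in the first case of Theorem \ref{thm:abs} and for $A=J$ in the second.

\begin{lemma}\label{lem:montel}
Let $s_0$ be a measurable function of $a$ with values in $\{0,1\}$ and $p\coloneqq\E s_0>0$. Let $s=(s_x)_{x\in\Z^d}$ be the family of its translates, and put
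\[
 Y_r(z)\coloneqq r^{-d}\,\E\langle s\varphi_r,R(z)s\psi_r\rangle.
\]
Then $\liminf_{r\to\infty}\max_{z\in B}|Y_r(z)|>0$ for every closed disc $B\subseteq\C_+$ of positive radius.
\end{lemma}

\begin{proof}
We claim that
\[
 r^{-d}\big(\E\langle s\varphi_r,As\psi_r\rangle-p^2\langle\varphi_r,A\psi_r\rangle\big)\to0.
\]
Replace each $s_x$ by its conditional expectation $s_x^{(\ell)}$ given the variables within distance $\ell$ of $x$. Since $A$ is bounded, this changes the expression by at most a constant times $\|s_0-s_0^{(\ell)}\|_{L_2(\PP)}$, uniformly in $r$. That norm tends to $0$ as $\ell\to\infty$. After the replacement, the expression vanishes for $c_0r>2\ell$, by independence. This proves the claim.

The functions $Y_r$ are holomorphic on the connected set $\C\setminus[-M,M]$ and locally bounded there, uniformly in $r$. For $|z|>M$,
\[
 R(z)=-z^{-1}P-z^{-2}P(J+a)P-\cdots.
\]
Moreover, $\langle s\varphi_r,as\psi_r\rangle=0$, as the supports are disjoint. By the claim and \eqref{eq:lr}, one Laurent coefficient of $Y_r$ stays bounded away from $0$: that of $z^{-1}$ in the first case, and that of $z^{-2}$ in the second. If a subsequence of $(Y_r)_r$ tended to $0$ on $B$, then by Vitali's theorem it would do so locally uniformly on $\C\setminus[-M,M]$. All its Laurent coefficients would then tend to $0$, a contradiction.
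\end{proof}

For a compact set $E\subseteq\R$, let
\[
 \omega_E(z)\coloneqq\frac1\pi\int_{\R\setminus E}\frac{\eta}{|\lambda-z|^2}\dd\lambda\quad(z\in\C_+)
\]
be the harmonic measure of its complement. We use the convention $\dist(\cdot,\emptyset)=\infty$. If $|E|\leq1$, then
\begin{equation}\label{eq:half}
 \omega_E(z)\geq\tfrac12\quad\text{whenever }\dist(\Re z,E)\geq\eta\text{ or }\eta=1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:abs}]
By Proposition \ref{prop:red}, it suffices to derive a contradiction from the assumption that $\PP(|E_0|>0)>0$ for some $\gamma$, $n$ and $I$. Put
\[
 D\coloneqq1210,\qquad\varepsilon\coloneqq\frac{1-\gamma}{8D},\qquad I^*\coloneqq I+[-3,3].
\]
At a density point $\lambda$ of $E_0$ we have $\omega_{E_0}(\lambda+\ii\eta)\to0$ as $\eta\downarrow0$. Considering discs with rational centres and radii, we find a non-random closed disc $B\subseteq I+\ii(0,1)$ such that
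\[
 s_x\coloneqq\1_{\{\max_B\omega_{E_x}\leq\varepsilon\}}
\]
has positive expectation. By Lemma \ref{lem:montel}, there is $c_1>0$ with $\max_B|Y_r|\geq c_1$ for all large $r$.

Let $k$ be a large integer. In the rest of the proof, $C$ may depend on everything chosen so far, but not on $k$. Put
\[
 \eta_*\coloneqq2^{-3dk},\qquad K\coloneqq n\log^\gamma(\e/\eta_*)\leq Ck^\gamma,\qquad\mathcal R\coloneqq I^*+\ii[\eta_*,1].
\]
Let $G(z)$ be the set of sites that are $K$-tame at $z$. By \eqref{eq:E},
\begin{equation}\label{eq:EG}
 z\in\mathcal R\text{ and }\dist(\Re z,E_x)\leq2\eta\quad\Longrightarrow\quad x\in G(z).
\end{equation}

\emph{Step 1: a distance at which tame sites interact weakly.} For $v\in\Z^d\setminus\{0\}$, let
\[
 \beta(v)\coloneqq\int_{I^*}\E\big[\1_{\{0,v\in G(\lambda+\ii\eta_*)\}}|R_{v0}(\lambda+\ii\eta_*)|\big]\dd\lambda.
\]
For $t\geq0$ we have $t\leq\min\{t,t^2/(K\eta_*)\}+K\eta_*$. So Proposition \ref{prop:pair} gives
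\[
 \sum_{0<|v|\leq2\cdot4^k/c_0}\beta(v)\leq CK+C4^{dk}K\eta_*\leq Ck^\gamma.
\]
The $k$ annuli $\{c_0r\leq|v|\leq2r/c_0\}$ with $r=2^l$, $k<l\leq2k$, have bounded overlap. Hence one of these values of $r$ satisfies
\begin{equation}\label{eq:weak}
 \sum_{c_0r\leq|v|\leq2r/c_0}\beta(v)\leq Ck^{\gamma-1}.
\end{equation}
Fix this $r$ and a point $z_0\in B$ with $|Y_r(z_0)|\geq c_1$. Let $\Lambda\coloneqq\{x\in\Z^d;|x|\leq r/c_0\}$ and $N\coloneqq\#\Lambda\leq Cr^d$.

\emph{Step 2: discarding exceptional energies.} Put $L\coloneqq k^2$. For large $k$ we have $L\geq\max\{L_0,K,\log N\}$; in particular, $K$-tame sites are $L$-tame. Let $\mathcal G$ be the set of points $\zeta=2^{-j}(l+\ii)\in\mathcal R$ with integers $l$ and $0\leq j\leq3dk$. For $\zeta\in\mathcal G$, let $Z_\zeta$ be the set given by Theorem \ref{thm:bessel} at $\zeta$, and let $I_\zeta$ be the open interval with centre $\Re\zeta$ and radius $2\Im\zeta$. For $x\in\Lambda$, define the compact set
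\[
 E'_x\coloneqq E_x\setminus\bigcup\{I_\zeta;\ \zeta\in\mathcal G,\ x\in Z_\zeta\}.
\]
On each of the $3dk+1$ rows of $\mathcal G$ we have $\sum_\zeta\Im\zeta\,(1+\Im R_{00}(\zeta))\leq C$. Indeed, $\mu(\R)\leq1$ and $\sum_l((t-l)^2+1)^{-1}\leq C$ for all $t\in\R$. Therefore
\[
 \E\sum_{x\in\Lambda}|E_x\setminus E_x'|\leq\sum_{\zeta\in\mathcal G}4\Im\zeta\ \E\#Z_\zeta\leq\frac{CkN}L=\frac{CN}k.
\]
Let $s'_x\coloneqq s_x\1_{\{\omega_{E'_x}(z_0)\leq2\varepsilon\}}$. If $s_x'\neq s_x$, then $|E_x\setminus E'_x|\geq\pi\varepsilon\Im z_0$. So the expected number of such $x\in\Lambda$ is at most $CN/k$. Since $\|R(z_0)\|\leq C$, it follows for large $k$ that
\begin{equation}\label{eq:start}
 r^{-d}\,|\E\langle s'\varphi_r,R(z_0)s'\psi_r\rangle|\geq c_1-Ck^{-1/2}\geq c_1/2.
\end{equation}

\emph{Step 3: a bound for the remaining sites.} For $z\in\mathcal R$, let
\[
 \Lambda(z)\coloneqq\{x\in\Lambda;\ \dist(\Re z,E_x')\leq2\eta\}\subseteq G(z).
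\]
We claim that
\begin{equation}\label{eq:norm}
 \|R(z)w\|^2\leq Ck^{602}N/\eta\quad\text{if }|w|\leq\1_{\Lambda(z)}.
\end{equation}
This is trivial if $\eta>1/2$ or $\Lambda(z)=\emptyset$. Otherwise, choose $\zeta=2^{-j}(l+\ii)$ with $2\eta\leq2^{-j}<4\eta$ and $|\Re\zeta-\Re z|\leq2^{-j-1}$. For every $x\in\Lambda(z)$, the set $E'_x$ meets $I_\zeta$. Hence $\zeta\in\mathcal G$, $x\notin Z_\zeta$, and $x\in G(\zeta)$ by \eqref{eq:EG}. Now \eqref{eq:norm} follows from \eqref{eq:bessel} at $\zeta$ and \eqref{eq:harnack}.

The set $\Lambda(z)$ grows as $z$ moves upwards. We integrate $R'=R^2$ along the vertical segment from $z$ to height $1$ and use \eqref{eq:ward} and \eqref{eq:norm}. For $|w|,|w'|\leq\1_{\Lambda(z)}$ this gives
\begin{equation}\label{eq:bil}
 |\langle w',R(z)w\rangle|\leq N+Ck^{602}N\int_{\eta_*}^1\frac{\dd t}t\leq Ck^{603}N.
\end{equation}

\emph{Step 4: Cauchy's formula.} Let $h_x$ be holomorphic on $\C_+$ with $\Re h_x=\omega_{E_x'}$. Let $\chi$ equal $1$ on $[0,1]$ and $0$ on $[2,\infty]$, and be affine in between. For $x\in\Lambda$ and $z\in\mathcal R$, define
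\[
 w_x(z)\coloneqq s_x'\,\chi\Big(\frac{\dist(\Re z,E_x')}\eta\Big)\,k^{-D(h_x(z)-h_x(z_0))}.
\]
This is a Lipschitz function of $z$. Only the factor involving $\chi$ fails to be holomorphic. Its gradient is at most $C/\eta$, and it vanishes unless $\eta\leq\dist(\Re z,E'_x)\leq2\eta$. If $s'_x=1$, then $\omega_{E'_x}(z_0)\leq2\varepsilon<1/2$. Together with \eqref{eq:half}, this shows that $w_x(z_0)=s_x'$ and
\begin{equation}\label{eq:w}
 |w_x(z)|\leq k^{2D\varepsilon}\1_{\Lambda(z)}(x),\qquad|\bar\partial w_x(z)|\leq\frac C\eta\,k^{2D\varepsilon-D/2}\1_{\Lambda(z)}(x)\quad\text{a.e.}
\end{equation}
Likewise, $|w_x|\leq k^{2D\varepsilon-D/2}$ on the top side of $\mathcal R$. On the vertical sides, $w_x=0$. Put
\[
 \Phi(z)\coloneqq r^{-d}\sum_{x,y\in\Lambda}\overline{\varphi_r(x)}\,\psi_r(y)\,w_x(z)w_y(z)R_{xy}(z).
\]
By \eqref{eq:start}, $\E|\Phi(z_0)|\geq c_1/2$. For large $k$, the distance from $B$ to $\partial\mathcal R$ is bounded below. So the Cauchy--Pompeiu formula yields
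\[
 |\Phi(z_0)|\leq C\int_{\partial\mathcal R}|\Phi(z)|\,|\mathrm{d}z|+\frac1\pi\iint_{\mathcal R}\frac{|\bar\partial\Phi(\lambda+\ii\eta)|}{|\lambda+\ii\eta-z_0|}\dd\lambda\dd\eta.
\]

We estimate the right-hand side. By \eqref{eq:bil} and \eqref{eq:w},
\[
 |\bar\partial\Phi|\leq Ck^{4D\varepsilon-D/2+603}/\eta=Ck^{4D\varepsilon-2}/\eta.
\]
Since $\log(1/\eta_*)\leq Ck$, the area integral is at most $Ck^{4D\varepsilon-1}$. The vertical sides contribute nothing. On the top side $\|R\|\leq1$, so it contributes at most $Ck^{4D\varepsilon-D}$. On the bottom side, only pairs $x,y\in G(z)$ with $c_0r\leq|x-y|\leq2r/c_0$ occur in $\Phi$. By \eqref{eq:w}, stationarity and \eqref{eq:weak}, the expected contribution of this side is at most $Ck^{4D\varepsilon+\gamma-1}$. Altogether,
\[
 c_1/2\leq Ck^{4D\varepsilon+\gamma-1}=Ck^{-(1-\gamma)/2}.
\]
This is false for large $k$.
\end{proof}

\section{Proofs}\label{sec:proofs}

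\subsection{Results in Section \ref{sec:mr}}

\begin{proof}[Proof of Corollary \ref{cor:ill}]
We again argue as in \cite{SW86}. The equation is equivalent to $(T-\lambda)q=\iota_0^*\delta_e$. It is solvable if and only if $U_e(\lambda)\coloneqq\int|t-\lambda|^{-2}\dd\mu_e(t)<\infty$. Let $S$ be the set of those $\lambda$ for which $U_0(\lambda)<\infty$ almost surely. If $\lambda\notin S$, then by ergodicity there is almost surely an edge $e$ with $U_e(\lambda)=\infty$. So it suffices to show that $\mu(S)=0$ almost surely.

Given all variables except $a_0$, let $S'$ be the set of those $\lambda$ with $U_0(\lambda)<\infty$ for $\varrho$-a.e.\ value of $a_0$. By Fubini's theorem and \eqref{eq:av}, $\mu(S\setminus S')=0$ almost surely. Let $\lambda\in S'$, and pick a value $\tilde a_0$ for which $U_0(\lambda)$ is finite. By dominated convergence,
\[
 \tilde R_{00}(\lambda+\ii\eta)=F_0+\ii\eta F_1+o(\eta)\quad\text{with }F_0\in\R,\ F_1>0.
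\]
We have $R_{00}=\tilde R_{00}/(1+(a_0-\tilde a_0)\tilde R_{00})$. If $1+(a_0-\tilde a_0)F_0=0$, then $\eta R_{00}(\lambda+\ii\eta)$ has a non-zero limit. Then $\lambda$ is an atom of $\mu$, which Theorem \ref{thm:net} excludes. Otherwise, $\Im R_{00}(\lambda+\ii\eta)\to0$. A finite measure gives no mass to the set on which its Poisson integral tends to $0$. Hence $\mu(S')=0$ almost surely.
\end{proof}

\subsection{Results in Section \ref{sec:abs}}

\begin{proof}[Proof of Lemma \ref{lem:lr}]
Denote the operator by $A$, and assume (i). Multiplying the test functions by $\e^{\ii x\cdot\theta_0}$ reduces the claim to $\theta_0=0$. The function $h_0$ is bounded and not constant, so it is not a polynomial. Its inverse Fourier transform is therefore not supported in $\{0\}$. Hence there are $\varphi,\psi\in C_c^\infty(\R^d)$, bounded by $1$ and with disjoint supports, such that $\int\overline{\hat\varphi}\,h_0\hat\psi\neq0$.

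Let $\varphi_r(x)\coloneqq\varphi(x/r)$ and $\psi_r(x)\coloneqq\psi(x/r)$. The functions $r^{-d}\hat\varphi_r(\xi/r)\1_{[-\pi r,\pi r]^d}(\xi)$ are Riemann sums and converge pointwise to $\hat\varphi(\xi)$. By Parseval's identity their $L_2$-norms converge to that of $\hat\varphi$, so they converge in $L_2(\R^d)$. The same holds for $\psi$. Since $h(\cdot/r)\to h_0$ boundedly a.e.,
\[
 r^{-d}\langle\varphi_r,A\psi_r\rangle\to(2\pi)^{-d}\int_{\R^d}\overline{\hat\varphi}\,h_0\hat\psi\neq0.
\]

Assume (ii), and let $v$ be a unit vector with $j_0(v)\neq0$. Let $U$ and $V$ be small balls around $v$ and $0$, and put $\varphi_r\coloneqq\1_{rU}$ and $\psi_r\coloneqq\1_{rV}$. Then
\[
 r^{-d}\langle\varphi_r,A\psi_r\rangle\to\int_U\int_V|x-y|^{-d}j_0\Big(\frac{x-y}{|x-y|}\Big)\dd y\dd x,
\]
which is non-zero if the balls are small enough. In both cases, \eqref{eq:lr} holds for small $c_0$.
\end{proof}

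\subsection{Results in Section \ref{sec:many}}

If \eqref{eq:key} fails, there are many ways to tune $m$ sites into resonance so that their Green's functions become almost linearly dependent. On the other hand, a given configuration contains few almost dependent sets. We begin with the latter statement, which is deterministic.

Let $(v_x)_{x\in X}$ be a finite family in a Hilbert space and $\kappa\in(0,1]$. Assume that
\begin{equation}\label{eq:fam}
 \|v_x\|\geq\kappa\quad(x\in X),\qquad\Big\|\sum_xc_xv_x\Big\|^2\leq\sum_x|c_x|^2\quad(c\in\C^X).
\end{equation}
By duality, the second condition is equivalent to Bessel's inequality $\sum_x|\langle v_x,g\rangle|^2\leq\|g\|^2$. We call a set $S\subseteq X$ with $m$ elements \textbf{$\kappa$-dependent} if there are $c_x\in\C$ with
\[
 \kappa\leq|c_x|\leq1\quad(x\in S),\qquad\Big\|\sum_{x\in S}c_xv_x\Big\|\leq\frac{\kappa^3}8\sqrt m.
\]

\begin{lemma}\label{lem:count}
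Assume \eqref{eq:fam}. Let $m\geq1$ and $N_1\geq\max\{\#X,m\}$. The number of $\kappa$-dependent sets with $m$ elements is at most $(C\kappa^{-12})^m(N_1/m)^{7m/8}$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Fix a $\kappa^3/8$-net $\mathcal N$ in $\{c\in\C;\kappa\leq|c|\leq1\}$ with $\#\mathcal N\leq C\kappa^{-6}$. Let $S$ be $\kappa$-dependent, and round its coefficients to $\mathcal N$. With the rounded coefficients, write $g(S')\coloneqq\sum_{x\in S'}c_xv_x$ for $S'\subseteq S$. By \eqref{eq:fam}, $\|g(S)\|\leq\kappa^3\sqrt m/4$.

By Bessel's inequality, at least $m/2$ elements $x\in S$ satisfy $|\langle v_x,g(S)\rangle|\leq\kappa^3/2$. Since $|c_x|\|v_x\|^2\geq\kappa^3$, they also satisfy $|\langle v_x,g(S\setminus\{x\})\rangle|\geq\kappa^3/2$. For such an $x$, whenever $S\setminus\{x\}$ is split into two parts, at least one part $S_1$ satisfies
\begin{equation}\label{eq:pred}
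 |\langle v_x,g(S_1)\rangle|\geq\kappa^3/4.
\end{equation}
For a uniformly random subset $S_1\subseteq S$, the probability that $x\notin S_1$ and \eqref{eq:pred} holds is thus at least $1/4$. Hence there are disjoint sets $S_1,S_2\subseteq S$ such that $\#S_2\geq m/8$ and \eqref{eq:pred} holds for all $x\in S_2$.

We now count. A set with at most $N'$ elements, where $N'\geq m$, has at most $\e^m(N'/m)^s$ subsets with at most $s$ elements. Indeed, the sum of $(m/N')^{\#S'}$ over all its subsets $S'$ is at most $\e^m$. So there are at most $\e^m(N_1/m)^{7m/8}$ choices for $S\setminus S_2$. Given this set, there are at most $(1+\#\mathcal N)^m$ choices for $S_1$ and its coefficients. They determine $g(S_1)$, and $\|g(S_1)\|^2\leq m$. By Bessel's inequality, at most $16m\kappa^{-6}$ elements of $X$ satisfy \eqref{eq:pred}. This leaves at most $(16\e\kappa^{-6})^m$ choices for $S_2$. Multiplying the three bounds proves the lemma.
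\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
Throughout, $L_0$ is taken large in terms of $n$ and $M$. Consider the inequalities
\begin{align}
 \sum_{x\in\Lambda}\eta^2\|R\delta_x\|^2&\leq L\eta N,\label{eq:E1}\\
 \sum_{x,y\in G,\,x\neq y}\min\Big\{1,\frac{|R_{yx}|^2}{(L\eta)^2}\Big\}&\leq\frac{LN}\eta.\label{eq:E2}
\end{align}
By \eqref{eq:ward} and Markov's inequality, \eqref{eq:E1} fails with probability at most $\E\Im R_{00}/L$. Next, $\min\{1,t^2/\sigma^2\}\leq\sigma^{-1}\min\{t,t^2/\sigma\}$ for $t\geq0$ and $\sigma>0$. Taking $\sigma=L\eta$ and using Proposition \ref{prop:pair} with $K=L$, we find that the left-hand side of \eqref{eq:E2} has expectation at most $CN/\eta$. So \eqref{eq:E2} fails with probability at most $C/L$.

Let $\mathcal B$ be the event that \eqref{eq:E1} and \eqref{eq:E2} hold, but \eqref{eq:key} fails. It remains to show that $\PP(\mathcal B)\leq1/L$, and we may assume $\mathcal B\neq\emptyset$. By \eqref{eq:ward} and \eqref{eq:tame},
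\begin{equation}\label{eq:sup}
 |(Rf)(x)|^2\leq4n^2L\Theta\leq N\quad(x\in G,\ \|f\|^2\leq\Theta).
\end{equation}
As $\mathcal B\neq\emptyset$, this forces $\Theta\geq L^{-2}$. Hence the non-random integer $m\coloneqq\lceil L^{14}\Theta\rceil$ satisfies
\begin{equation}\label{eq:m}
 L^{14}\Theta\leq m\leq2L^{-286}\eta N.
\end{equation}

\emph{Step 1: many weakly interacting sets.} Fix $a\in\mathcal B$ and a vector $f$ violating \eqref{eq:key}. By \eqref{eq:sup}, the values $|(Rf)(x)|\geq1$ with $x\in G$ fall into at most $L$ intervals $[2^l,2^{l+1})$, $l\geq0$. After dividing $f$ by a suitable $2^l$, we obtain a set $W\subseteq G$ with
\[
 \#W\geq N/L^2,\qquad1\leq|(Rf)(x)|\leq2\quad(x\in W),\qquad\|f\|^2\leq\Theta.
\]
Call a set $S\subseteq W$ with $m$ elements \emph{separated} if
\[
 \sum_{y\in S\setminus\{x\}}|R_{yx}|^2\leq(L\eta)^2\quad(x\in S).
\]
By \eqref{eq:m}, $2m\leq\#W$. Restrict the sum in \eqref{eq:E2} to a uniformly random subset of $W$ with $2m$ elements. The mean of the restricted sum is at most
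\[
 \Big(\frac{2m}{\#W}\Big)^2\frac{LN}\eta\leq\frac{4m^2L^5}{\eta N}\leq\frac m2.
\]
So with probability at least $1/2$, the restricted sum is at most $m$. In that case the sum over $y$ is less than $1$ for at least $m$ elements $x$, and any $m$ of them form a separated set. Since $\binom{2m}m\leq4^m/2$, a proportion of at least $4^{-m}$ of all $m$-element subsets of $W$ is separated. The number of separated sets is thus at least
\begin{equation}\label{eq:many}
 4^{-m}\binom{\#W}m\geq\Big(\frac N{4L^2m}\Big)^m.
\end{equation}

\emph{Step 2: tuning a separated set into resonance.} Put $\kappa\coloneqq L^{-2}$ and $N_1\coloneqq L^6\eta N$. For any configuration $\tilde a$, define
\[
 v_x\coloneqq\eta\tilde R\delta_x,\qquad X(\tilde a)\coloneqq\{x\in\Lambda;\ \|v_x\|\geq\kappa\}.
\]
The family $(v_x)_{x\in X(\tilde a)}$ satisfies \eqref{eq:fam}, because $\|\eta\tilde R\|\leq1$. For $S\subseteq\Lambda$ with $m$ elements, let $\mathcal D_S$ be the set of all $\tilde a$ such that $\#X(\tilde a)\leq N_1$ and $S$ is a $\kappa$-dependent subset of $X(\tilde a)$.

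Let $S$ be separated. Let $\tilde a\in(\spt\varrho)^\X$ agree with $a$ outside $S$ and satisfy
\begin{equation}\label{eq:tune}
 |\tilde a_x-\tau_x|\leq\eta\quad(x\in S).
\end{equation}
Here and below, $\tau_x$ and $t_x$ refer to the original configuration $a$. We claim that $\tilde a\in\mathcal D_S$.

Let $b\coloneqq\tilde a-a$ and $x\in S$. By tameness and \eqref{eq:tame},
\[
 \frac1{2n}\leq|b_x|\leq2M,\qquad|1+b_xR_{xx}|=\frac{|\tilde a_x-t_x|}{|a_x-t_x|}\leq4nL\eta.
\]
Since $S$ is separated, it follows that $\|(1+bR)\delta_x\|\leq(4n+2M)L\eta$. By \eqref{eq:res} we have $R=\tilde R(1+bR)$, so
\[
 \frac1{3M}\leq|R_{xx}|\leq\|\tilde R^*\delta_x\|\,\|(1+bR)\delta_x\|\leq(4n+2M)L\|v_x\|.
\]
Hence $\|v_x\|\geq\kappa$, that is, $S\subseteq X(\tilde a)$.

Next, the numbers $c_x\coloneqq b_x(Rf)(x)/(4M)$ satisfy $\kappa\leq|c_x|\leq1$ for $x\in S$. By \eqref{eq:res} and \eqref{eq:m},
\[
 \Big\|\sum_{x\in S}c_xv_x\Big\|=\frac{\|\eta\tilde RbRf\|}{4M}=\frac{\|\eta(R-\tilde R)f\|}{4M}\leq\sqrt\Theta\leq L^{-7}\sqrt m\leq\frac{\kappa^3}8\sqrt m.
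\]
So $S$ is $\kappa$-dependent.

Finally, $\eta(R-\tilde R)$ has rank at most $m$ and norm at most $2$. Its Hilbert--Schmidt norm is therefore at most $2\sqrt m$. With \eqref{eq:E1} we obtain
\[
 \#X(\tilde a)\leq\kappa^{-2}\sum_{x\in\Lambda}\|v_x\|^2\leq L^4\big(\sqrt{L\eta N}+2\sqrt m\big)^2\leq N_1.
\]
This proves the claim.

\emph{Step 3: double counting.} Drawing the variables in a fixed set $S$ again preserves $\PP$. Summing over all $S\subseteq\Lambda$ with $m$ elements, we get
\[
 \sum_S\PP(\mathcal D_S)=\E\sum_S\varrho^{\otimes S}\big(\{\tilde a_S;\ (\tilde a_S,a_{\X\setminus S})\in\mathcal D_S\}\big).
\]
Since $\tau_x\in Q_n$, condition \eqref{eq:tune} has $\varrho^{\otimes S}$-measure at least $(\eta/n)^m$. By Step 2 and \eqref{eq:many}, the sum under the expectation is at least $(\eta N/(4nL^2m))^m$ for every $a\in\mathcal B$.

By Lemma \ref{lem:count}, every configuration lies in at most $(CL^{24})^m(L^6\eta N/m)^{7m/8}$ of the sets $\mathcal D_S$. This bounds the left-hand side. Comparing the two bounds and using \eqref{eq:m}, we conclude that
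\[
 \PP(\mathcal B)^{1/m}\leq CL^{2+24+21/4}\Big(\frac m{\eta N}\Big)^{1/8}\leq L^{32}\cdot L^{-35}.
\]
In particular, $\PP(\mathcal B)\leq1/L$.
\end{proof}

\section{Conclusion}\label{sec:con}

In two or more dimensions, independent bounded disorder with a density never localises a resonance of a lossless network. The only feature of the divergence form structure that we used, apart from translation invariance, is the discontinuity of the symbol of the projection onto gradient fields. This is why the result extends to random potentials with dipolar hopping and to other discontinuous symbols.

Three questions are not settled here. We do not decide whether the spectrum is absolutely continuous or singular continuous. The rate in \eqref{eq:ld} is logarithmic and holds along a sequence of scales, whereas the physics literature suggests a power law. Finally, our proof uses that each random parameter enters with rank one. It therefore does not cover random inclusions in the continuum, where each inclusion carries infinitely many multipole modes.

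\end{document}
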